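# Finiteness of Ramanujan complexes outside type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an adjoint, absolutely simple $p$-adic group of rank at least 2 whose absolute type is not $A_n$, $B_3$, $D_4$, $D_5$ or $E_6$. We prove that only finitely many conjugacy classes of lattices in $G$ give Ramanujan quotients of its building. For split $\mathrm{SO}_{2n+1}$ with $n\ge18$ there are none. For $\mathrm{PGSp}_4$, the Riemann Hypothesis of Fang, Li and Wang fails for all but finitely many quotients, by the largest possible margin.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. Let $\mathbf G$ be an adjoint, absolutely simple $F$-group of $F$-rank at least 2. Put $G=\mathbf G(F)$, and let $K$ be the stabilizer of a special vertex of its building. Every lattice $\Gamma\subset G$ is cocompact.

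Call $\Gamma$ **Ramanujan** if every infinite-dimensional irreducible $\pi\subset L^2(\Gamma\backslash G)$ with $\pi^K\ne0$ is tempered. We allow torsion. The definition using Iwahori-fixed vectors [LLP] is more restrictive, so our results apply to it too. The problem is to decide which groups have infinitely many Ramanujan lattices up to conjugacy.

### Previous results

Infinite families in higher rank were constructed for $\mathrm{PGL}_n$ in positive characteristic by Li [Li], Lubotzky–Samuels–Vishne [LSV] and Sarveniazi [Sa], and for its inner forms by First [Fi]. Dalal–Mínguez–Zou [DMZ] recently treated $p$-adic linear and unitary groups, conditionally on the endoscopic classification. All these groups have absolute type $A$.

Evra, Gerbelli-Gauthier and Gustafsson [EGG, §1] record that no family is known for any group that is not a form of $\mathrm{PGL}_n$, and single out $\mathrm{SO}_5\cong\mathrm{PGSp}_4$. For that group they construct some non-Ramanujan congruence quotients and conditionally prove a weaker "density-Ramanujan" property.

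It is classical that suitable congruence subgroups have non-tempered spectrum [BLS]. This does not exclude Ramanujan families, since one may vary the level structure, the rational form and the number field. The Alon–Boppana theorems [Li, Fi] give only the tempered bound as a lower bound.

### New results

Let $G^+$ be the image in $G$ of the simply connected cover. The quotient $G/G^+$ is a finite abelian group, of order $b$ say. For a Hecke operator $T$, let $\|T\|_\Gamma$ be its norm on the orthogonal complement of the $G^+$-invariant functions in $L^2(\Gamma\backslash G/K)$.

**Theorem A.** *Suppose the absolute type of $\mathbf G$ is one of*
$$B_n\ (n\ne3),\quad C_n,\quad D_n\ (n\ge6),\quad G_2,\quad F_4,\quad E_7,\quad E_8 .$$
*Then $G$ has only finitely many conjugacy classes of Ramanujan lattices. More precisely, there are nonzero Hecke operators $T_j$ and $c>0$ such that, for every $j\ge1$ and every sequence of pairwise non-conjugate lattices $\Gamma_i$,*
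$$\liminf_{i\to\infty}\|T_j\|_{\Gamma_i}\ \ge\ c\,q^{j/4}\,\|T_j\|_{L^2(G/K)} .$$

**Theorem B.** *For $n\ge18$ and every $F$, the split group $\mathrm{SO}_{2n+1}(F)$ has no Ramanujan lattice.*

Fang, Li and Wang [FLW] count closed geodesics in quotients of the building of $\mathrm{PGSp}_4(F)$ using, among other operators, an operator $L_{P_1}$ on directed edges. Their Riemann Hypothesis is equivalent to the Ramanujan property. It says that the nontrivial eigenvalues of $L_{P_1}$ have modulus $q^{3/2}$ or $q$.

**Theorem C.** *For all but finitely many conjugacy classes of torsion-free, type-preserving lattices in $\mathrm{PGSp}_4(F)$, the operator $L_{P_1}$ has the nontrivial eigenvalue $q^2$. This is the largest modulus that a nontrivial eigenvalue can have.*

These results are unconditional. We do not settle the types $B_3,D_4,D_5,E_6$. For $B_3$, Lemma 2.1 and Proposition 4.3 show that, up to conjugacy, the Ramanujan lattices lie in finitely many commensurability classes.

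### Method

Lemma 2.1 adapts to vertex operators the idea of [FLW] that the Ramanujan property is a square-root bound for the operator that continues geodesics. For $\mathrm{PGSp}_4$ a directed edge has $q^3$ continuations, so the bound is $q^{3/2}$. Inside a sub-building for $\mathrm{SO}_4$ an edge still has $q^2$ continuations. Hence the image of such a sub-building must fill a definite proportion of any Ramanujan quotient. Our main work is to show that in every large quotient some such image is thin.

The use of subgroup orbits to produce non-tempered spectrum goes back to Burger–Li–Sarnak [BLS]. The inequality $2d_H>d_G$ below is the Benoist–Kobayashi condition for $L^2(G/H)$ to be non-tempered [BK].

## 2. Thin orbits force large eigenvalues

From now on $\mathbf G$ has one of the types in Theorem A, or type $B_3$. Let $\mathbf S$ be a maximal split torus whose apartment contains the vertex fixed by $K$.

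We define a cocharacter $\lambda$ of $\mathbf S$ and a family $\mathcal H$ of reductive subgroups containing its image. Write $d_G$ and $d_H$ for the sums of the positive weights of $\lambda$ on $\operatorname{Lie}G$ and on $\operatorname{Lie}H$, for $H\in\mathcal H$.

**Sphere types: $B_2=C_2$, $B_3$, $B_4$, $G_2$.** Here $\mathbf G$ acts on a quadratic space $(V_F,Q_F)$ of dimension $m$. This is the standard representation for $B_n$, with $m=2n+1$, and the trace-zero octonions for $G_2$, with $m=7$.

For $B_n$, let $\lambda$ scale one hyperbolic pair by $t^{\pm1}$. For $G_2$, let $\lambda$ be the coroot of a long root. In both cases $\lambda$ fixes a hyperbolic pair $f,f'$. Put $x_a=f+af'$, so that $Q_F(x_a)=a$. Let $\mathcal H$ consist of the stabilizers of the $x_a$, for $a\in F^\times$.

The group $G$ is transitive on each sphere $\{Q_F=a\}$, and $\operatorname{Lie}G/\operatorname{Lie}H\cong x_a^\perp$. Thus $(d_G,d_H)=(m-2,m-3)$ for $B_n$, and $(6,4)$ for $G_2$.

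**Involution types: all the others.** We use Bourbaki's numbering. Let $\omega$ be the fundamental coweight of the node in the table. Over $\bar F$, the connected centralizer $H$ of $\omega(-1)$ has the indicated type. "Highest coroot" means the coroot of the highest root.

| $\mathbf G$ | node | $H$ | $\lambda$ | $d_G$ | $d_H$ |
|---|---|---|---|---|---|
| $B_n,\ n\ge5$ | 2 | $D_2B_{n-2}$ | $e_3$ | $2n-1$ | $2n-5$ |
| $C_3$ | 2 | $C_2C_1$ | $e_1+e_3$ | 10 | 6 |
| $C_n,\ n\ge4$ | 2 | $C_2C_{n-2}$ | $e_1+e_2+e_3+e_4$ | $8n-12$ | $4n-4$ |
| $D_n,\ n\ge6$ | 2 | $D_2D_{n-2}$ | $e_3+e_4$ | $4n-6$ | $4n-14$ |
| $F_4$ | 4 | $B_4$ | highest coroot of $B_4$ | 16 | 12 |
| $E_7$ | 1 | $A_1D_6$ | highest coroot of $D_6$ | 34 | 18 |
| $E_8$ | 8 | $A_1E_7$ | highest coroot of $E_7$ | 58 | 34 |

We use the following part of Tits's classification [Ti].

> **(T)** Over a $p$-adic field, the following nodes are distinguished in the Tits index of every form: nodes 1 and 2 of $B_r$ ($r\ge3$), the even nodes of $C_r$, node 2 of a non-trialitarian $D_r$ ($r\ge4$), and node 1 of $E_7$. Groups of type $G_2,F_4,E_8$ are split, as are groups of type $C_3$ and rank at least 2.

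By (T), we can take $\lambda$ in $\mathbf S$ after conjugation. Consider the involutions of $G$ that commute with $\lambda$ and whose centralizers have the tabulated value of $d_H$. By finiteness of local Galois cohomology, they form finitely many classes under the centralizer of $\lambda$. Fix a finite set $\Theta$ of representatives, and let $\mathcal H$ consist of their connected centralizers.

In every case $2d_H-d_G\ge1$.

Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$. Define
$$\delta(\Gamma)=\inf\{\mu(\Gamma\backslash\Gamma gHK):\ H\in\mathcal H,\ g\in G,\ \Gamma\backslash\Gamma gH\text{ compact}\},$$
with $\inf\emptyset=1$. For lattices $\Gamma'\subset\Gamma$ we have
$$\delta(\Gamma')\le\delta(\Gamma)\le[\Gamma:\Gamma']\,\delta(\Gamma').\tag{1}$$
Put $t=\lambda(\varpi)$ and $T_j\phi(x)=\int_K\phi(x\kappa t^j)\,d\kappa$, where $K$ has volume 1.

**Lemma 2.1.** *There is $c_0>0$ such that, for all $j$ and $\Gamma$,*
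$$\|T_j\|_\Gamma\ge c_0q^{-j(d_G-d_H)}-b\,\delta(\Gamma).$$

*Proof.* Let $\phi$ be the indicator function of $Y=\Gamma\backslash\Gamma gHK$. Put $K_j=K\cap t^jKt^{-j}$. If $h\in H$ and $\kappa\in(K\cap H)K_j$, then $\Gamma gh\kappa t^j\in Y$, because $t\in H$. Hence
$$T_j\phi\ \ge\ \frac{[K\cap H:K_j\cap H]}{[K:K_j]}\,\phi .$$
The denominator is at most $c_0^{-1}q^{jd_G}$, by the standard volume estimate for $Kt^jK$ [Wa, §I.1].

Let $N\subset H$ be the unipotent subgroup on which $\lambda$ has positive weights. Conjugation by $t^j$ multiplies its Haar measure by $q^{-jd_H}$. So the numerator is at least $[K\cap N:K_j\cap N]\ge q^{jd_H}$.

The projection of $\phi$ to the $G^+$-invariant functions has squared norm at most $b\mu(Y)^2$. Therefore
$$c_0q^{-j(d_G-d_H)}\mu(Y)\le\langle T_j\phi,\phi\rangle\le b\mu(Y)^2+\|T_j\|_\Gamma\,\mu(Y).$$
Divide by $\mu(Y)$ and take the infimum. ∎

**Theorem 2.2.** *For the types in Theorem A and every $\varepsilon>0$, only finitely many conjugacy classes of lattices satisfy $\delta(\Gamma)\ge\varepsilon$.*

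*Deduction of Theorem A.* The norm of $T_j$ on $L^2(G/K)$ is $\Xi(t^j)$, where $\Xi$ is Harish-Chandra's function. It satisfies $\Xi(t^j)\le C(1+j)^Cq^{-jd_G/2}$ [Wa, §II.1]. Since $d_H-d_G/2\ge1/2$, Lemma 2.1 and Theorem 2.2 give the stated inequality. A Ramanujan lattice has $\|T_j\|_\Gamma\le\Xi(t^j)$ [CHH]. Taking $j$ with $cq^{j/4}>1$ gives finiteness. ∎

### Arithmetic setup

By Margulis's arithmeticity theorem [Ma, Ch. IX], each lattice $\Gamma$ arises from a totally real field $k$, a place $v$ with $k_v\cong F$, and a $k$-form of $\mathbf G$ that is compact at all real places. We also denote this form by $\mathbf G$. It is adjoint, so $\Gamma\subset\mathbf G(k)$ [BP, Prop. 1.2].

Thus $\Gamma$ is contained in a **full lattice**
$$\mathbf G(k)\cap\prod_{w\ne v}C_w .$$
Here $w$ runs over finite places, each $C_w$ is a maximal compact subgroup of $\mathbf G(k_w)$, and the product is compact open in $\mathbf G(\mathbb A_f^v)$.

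We use two standard facts [PR, Chs. 5 and 7].

* The simply connected cover $\tilde{\mathbf G}$ has strong approximation: $\tilde{\mathbf G}(k)$ is dense in $\tilde{\mathbf G}(\mathbb A_f^v)$.
* Every reductive $k$-subgroup $\mathbf H$ is anisotropic, so $\Gamma\cap\mathbf H(k)$ is cocompact in $\mathbf H(F)$.

Sections 3 and 4 prove Theorem 2.2 for full lattices. Section 5 proves it for the subgroups of a fixed lattice. By (1), these two statements imply the theorem.

## 3. Full lattices: involution types

We will use pseudo-finite fields, such as nonprincipal ultraproducts of the fields $\mathbb F_\ell$ and their finite extensions. Over such a field every geometrically irreducible variety has a point. In particular, torsors under connected groups are trivial and connected reductive groups are quasi-split.

**Lemma 3.1.** *There is an involution $\theta\in\mathbf G(k)$, with connected centralizer $\mathbf H$ of the tabulated type, such that:*

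1. *$\mathbf H$ contains a maximal split torus of $\mathbf G$ over $k_w$ for every finite $w\ne v$, and also over every pseudo-finite field containing $k$;*
2. *$\theta$ is $G$-conjugate to an element of $\Theta$.*

*Proof.* Write $\mathbf G$ as the twist of a quasi-split adjoint group $\mathbf G^*$ by $\xi\in H^1(k,\mathbf G^*)$. Let $\mathbf T^*$ be a maximal $k$-torus of a Borel $k$-subgroup. The coweight $\omega$ is defined over $k$. Let $\mathbf M^*$ be its centralizer, and let $\mathbf H^*$ be the connected centralizer of $\omega(-1)$. Then $\mathbf T^*\subset\mathbf M^*\subset\mathbf H^*$, and $\mathbf H^*$ is semisimple. We lift $\xi$ to $\mathbf H^*$.

*Finite places.* By (T), $\mathbf G$ has a parabolic $k_w$-subgroup of the type defined by $\omega$. Hence $\xi_w$ comes from $H^1(k_w,\mathbf M^*)$. Let $\eta_w\in H^1(k_w,\mathbf H^*)$ be the image of such a lift, chosen trivial when $\xi_w$ is trivial. The twist of $\mathbf H^*$ by $\eta_w$ contains a Levi subgroup of a parabolic $k_w$-subgroup of $\mathbf G$. So it contains a maximal split torus.

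*Real places.* Since $\mathbf G(k_w)$ is compact, complex conjugation acts on the diagram of $\mathbf G^*$ by the opposition involution. By the table, the same then holds for $\mathbf H^*$. (The action is nontrivial only for $D_n$ with $n$ odd, and then $n-2$ is odd too.) So $\mathbf H^*$ has an anisotropic maximal torus $\mathbf T$ over $k_w$. The map $H^1(k_w,\mathbf T)\to H^1(k_w,\mathbf G^*)$ is onto [Ko, Lemma 10.2]. This gives a lift $\eta_w$ of $\xi_w$.

*Globalization.* We use Kottwitz's theorem [Ko, Thm. 1.2, Prop. 2.6]. For a semisimple group, $H^1$ at a finite place equals the local Galois coinvariants of the algebraic fundamental group $\pi_1$. A family of local classes is global if and only if its invariants sum to zero in the global coinvariants.

The map $\pi_1(\mathbf H^*)\to\pi_1(\mathbf G^*)$ is onto. Call its kernel $J$. The sum of the invariants of the $\eta_w$ maps to zero for $\mathbf G^*$, because $\xi$ is global. By right exactness of coinvariants, this sum is the image of some $z\in J$.

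Replace $\eta_v$ by $\eta_v-z$. This does not change its image $\xi_v$, and the family now comes from some $\eta\in H^1(k,\mathbf H^*)$. By the Hasse principle for adjoint groups [PR, Thm. 6.22], $\eta$ maps to $\xi$. Twisting by $\eta$ gives $\mathbf H\subset\mathbf G$, and the central element $\omega(-1)$ of $\mathbf H^*$ gives $\theta$.

We have proved (1) for $k_w$. Over a pseudo-finite field $\eta$ becomes trivial, and $\mathbf T^*$ contains a maximal split torus.

For (2), apply (T) to the simple factors of $\mathbf H$ over $F$. Except in type $C_3$, it shows that the tabulated class of cocharacters of $\mathbf H$ has an $F$-rational member. In type $C_3$ we have $J=0$, since $\mathrm{Sp}_4\times\mathrm{Sp}_2$ is simply connected. So $\eta_v$ was not changed and $\mathbf H$ is split over $F$, which gives the same conclusion. Finally, $F$-cocharacters of $\mathbf G$ that are conjugate over $\bar F$ are conjugate under $G$. ∎

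**Proposition 3.2.** *For involution types, only finitely many conjugacy classes of full lattices have $\delta\ge\varepsilon$.*

*Proof.* Let $\Gamma$ be full, and take $\theta$ from Lemma 3.1. Each $C_w$ is the stabilizer of a point $y_w$ of the building at $w$, and $\theta\in C_w$ for almost all $w$.

For every finite $w\ne v$, the element $\theta$ centralizes a maximal split torus, so it acts on the corresponding apartment by a translation. Having finite order, it fixes that apartment pointwise. Since $\tilde{\mathbf G}(k_w)$ is transitive on apartments, some conjugate of $\theta$ under this group fixes $y_w$. By strong approximation we may therefore assume $\theta\in\Gamma$.

Choose $g$ with $g^{-1}\theta g\in\Theta$, and let $H\in\mathcal H$ be the connected centralizer of this element. The orbit $\Gamma\backslash\Gamma gH$ is compact. For every $x\in\Gamma gHK$, the group $x^{-1}\Gamma x$ meets the set $\Sigma$ of $K$-conjugates of elements of $\Theta$. Hence
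$$\delta(\Gamma)\le\mu\{x:\ x^{-1}\Gamma x\cap\Sigma\ne\emptyset\}.$$

The set $\Sigma$ is compact, is independent of $\Gamma$, and does not contain 1. For such a set, the right side tends to zero along every sequence of pairwise non-conjugate lattices. This is the Benjamini–Schramm convergence theorem of Gelander and Levit [GL, Thm. 1.1 and §3], which applies because $G$ is centre-free, simple, of rank at least 2 and of characteristic zero. ∎

## 4. Full lattices: sphere types

The construction and Lemmas 4.1 and 4.2 apply to $G_2$ and to every $B_n$ with $n\ge2$.

Let $\Gamma$ be full. Let $k$ have degree $d$ and discriminant $D$. The group $\mathbf G$ acts on a totally positive definite quadratic space $(V,Q)$ over $k$, of odd dimension $m\ge5$. Put $B(x,y)=Q(x+y)-Q(x)-Q(y)$.

### Local lattices

Suppose $L_w\subset V_w$ is a lattice and $c_w\in k_w^\times$ satisfies $c_wQ(L_w)\subset O_w$. The *radical* of the reduction of $c_wQ$ consists of its zeros in the radical of the reduced bilinear form. Let $r_w$ be its codimension. Let $\Delta_w\in O_w$ be the Gram determinant of $c_wB$ on $L_w$.

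**Lemma 4.1.** *For each finite $w\ne v$ there is such a pair with $L_w$ stable under $C_w$ and $r_w\ge3$. It can be chosen so that $r_w=m$ only if $\mathbf G$ is split at $w$ and $C_w$ is hyperspecial.*

*Proof.* In type $B$ we use Watson's transformation. Choose a pair with $L_w$ stable that minimizes the valuation of $\Delta_w$. Replace $L_w$ by the preimage of the radical, and $c_w$ by $c_w/\varpi_w$. This is another such pair, and the valuation changes by $2r_w-m$. So $r_w\ge m/2$, and hence $r_w\ge3$. If $r_w=m$, then $V_w$ is split and $C_w=\mathrm{SO}(L_w)$ is hyperspecial.

In type $G_2$, take a weight basis $(e_\chi)$ of the standard lattice. The form is $-x_0^2-\sum_{i=1}^3x_ix_{-i}$, and the nonzero weights are the short roots. The stabilizer of a vertex $y$ of the standard apartment preserves
$$\bigoplus_\chi\varpi_w^{\lceil s-\chi(y)\rceil}O_we_\chi$$
for every real $s$, as one sees on the torus and the root groups.

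At the three vertices of an alcove, the positive short roots take the values $(0,0,0)$, $(0,\frac12,\frac12)$ and $(\frac13,\frac13,\frac23)$. Take $(s,c_w)=(0,1)$, $(0,1)$ and $(\frac13,\varpi_w^{-1})$ respectively. Then $r_w=7,3,6$. ∎

For almost all $w$ we take $c_w=1$ and the completion of one fixed global lattice.

At $v$, choose $c_v$ with $c_vQ=Q_F$. Let $L_v$ be a fixed integral lattice in $V_F$ with $r_v\ge3$ that contains $f,f'$. When $\mathbf G$ is split over $F$, we take the standard lattice, whose stabilizer is $K$. Let $K'$ be the stabilizer of $L_v$ in $K$.

Call $w$ *bad* if $r_w<m$. Write $q_w$ for the order of the residue field at $w$.

### Choice of a sphere

Let $\mathfrak c$ be the fractional ideal with local generators $c_w$. Choose a totally positive $a\in\mathfrak c^{-1}$ of minimal norm. An argument of Chalk [Ch] gives
$$\mathrm N(a\mathfrak c)\le\sqrt D.\tag{2}$$
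Indeed, otherwise Minkowski's theorem gives $0\ne a'\in\mathfrak c^{-1}$ with $|a'|_w<|a|_w$ at every real place. Then $a\pm a'$ are totally positive and $\mathrm N(a+a')\,\mathrm N(a-a')<\mathrm N(a)^2$, contradicting minimality.

Let $Z$ be the quadric $Q=a$. Put
$$\Omega_w=\{x\in Z(k_w)\cap L_w:\ c_wB(x,L_w)=O_w\},$$
$$\mathcal X=\{x\in Z(k):\ x\in\Omega_w\text{ for all finite }w\ne v\}.$$
The set $\mathcal X$ is $\Gamma$-stable, closed and discrete in $Z(F)$. Define a function on $\Gamma\backslash G$ by
$$N(g)=\#(\mathcal X\cap g\Omega_v).$$

**Lemma 4.2.** *The function $N$ has the same mean $\mathfrak m$ on every $G^+$-orbit in $\Gamma\backslash G$, and*
$$0<\mathfrak m\le\kappa_m^{\,d}\,D^{-m/4}\prod_{w\text{ bad}}\frac{6}{5\sqrt{q_w}},\qquad \kappa_m=\frac{15}{\pi^2}\cdot\frac{(2\pi)^{m/2}}{\Gamma(m/2)} .$$

*Proof.* We use Siegel's formula in Weil's form [We]. The set $Z(k)$ is nonempty by Hasse–Minkowski. The stabilizer in $\tilde{\mathbf G}$ of a point of $Z(k)$ is a form of $\mathrm{Spin}_{m-1}$ or $\mathrm{SL}_3$, so it is semisimple and simply connected. Kneser's vanishing theorem, the Hasse principle and transitivity on real spheres show that $Z(k)$ and $Z(\mathbb A)$ are single orbits. Both groups have Tamagawa number 1. Unfolding gives
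$$\int_{\tilde{\mathbf G}(k)\backslash\tilde{\mathbf G}(\mathbb A)}\ \sum_{x\in Z(k)}\phi(g^{-1}x)\,dg=D^{-(m-1)/2}\prod_w\int_{Z(k_w)}\phi_w\,|dx/dQ|_w .$$

Take $\phi_w=1$ at real places and $\phi_w=1_{\Omega_w}$ at finite $w\ne v$. Take $\phi_v=1_{s\Omega_v}$, with $s\in G$. By strong approximation, the left side is the mean of $N$ on the $G^+$-orbit of $\Gamma s$. The right side does not depend on $s$.

Let $\Delta$ be the Gram determinant of $B$ in the $k$-basis that defines $dx$. A real place contributes
$$(2\pi)^{m/2}\,\Gamma(m/2)^{-1}\,|a|_w^{m/2-1}\,|\Delta|_w^{-1/2}.$$
By a change of basis and Hensel's lemma, a finite place contributes
$$|\Delta|_w^{-1/2}\,|c_w|_w^{1-m/2}\,|\Delta_w|_w^{1/2}\,\sigma_w .$$
Here $q_w^{m-1}\sigma_w$ is the number of smooth solutions of $c_wQ=c_wa$ in $L_w/\varpi_wL_w$. Only smooth points occur in $\Omega_w$, so this also holds at dyadic places.

The reduction contains a hyperbolic plane, so $\sigma_w>0$. A nonsingular quadratic form in $r$ variables over $\mathbb F_{q_w}$ takes each value $q_w^{r-1}$ times, up to an error of at most $q_w^{\lfloor r/2\rfloor}$. Thus $|\sigma_w-1|\le q_w^{-2}$ when $w$ is not bad, and so $\mathfrak m>0$. When $w$ is bad, $\varpi_w$ divides $\Delta_w$, and
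$$|\Delta_w|_w^{1/2}\sigma_w\le q_w^{-1/2}(1+q_w^{-1})\le\tfrac65\,q_w^{-1/2}(1+q_w^{-2}).$$

Now multiply over all places. The powers of $\Delta$ cancel. The powers of $a$ and $c_w$ give $\mathrm N(a\mathfrak c)^{m/2-1}$, which is at most $D^{(m-2)/4}$ by (2). Finally,
$$\prod_w(1+q_w^{-2})\le(\zeta(2)/\zeta(4))^d=(15/\pi^2)^d.\qquad∎$$

**Proposition 4.3.** *For sphere types, only finitely many conjugacy classes of full lattices have $\delta\ge\varepsilon$.*

*Proof.* Since $\mathfrak m>0$, there is some $x\in\mathcal X$. Write $x=gx_0$, where $x_0=f+c_vaf'\in\Omega_v$. Let $H\in\mathcal H$ be the stabilizer of $x_0$. The orbit $\Gamma\backslash\Gamma gH$ is compact, and $N\ge1$ on $\Gamma gHK'$. Thus $\delta(\Gamma)\le[K:K']\,\mathfrak m$.

We have $\kappa_m\le45^{m/4}$. For $m=5$ this follows from $\kappa_5<114<45^{5/4}$. For $m\ge7$ it follows from $\kappa_m\le(4\pi^2)^{m/4}$. Hence
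$$\varepsilon\le[K:K']\left(\frac{45^d}{D}\right)^{m/4}\prod_{w\text{ bad}}\frac6{5\sqrt{q_w}},$$
and every factor in the last product is less than 1.

Odlyzko's unconditional bound for totally real fields is $\liminf_{d\to\infty}D^{1/d}\ge60.8$ [Od]. So $d$ and $D$ are bounded, as are the norms of the bad places. This leaves finitely many choices of $k$, of $k_v\cong F$, and of the set of bad places.

The form $\mathbf G$ is split at all finite places other than $v$ and the bad ones, so there are finitely many possible forms. Each $\mathbf G(k_w)$ has finitely many conjugacy classes of maximal compact subgroups, and the hyperspecial ones are all conjugate. So $C=\prod C_w$ lies in finitely many adelic conjugacy classes. The set $\mathbf G(k)\backslash\mathbf G(\mathbb A_f^v)/C$ is finite, so each such class gives finitely many conjugacy classes of lattices. ∎

## 5. Subgroups of a fixed lattice

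**Proposition 5.1.** *For the types in Theorem A, a lattice $\Gamma_0$ has only finitely many subgroups of finite index with $\delta\ge\varepsilon$.*

Fix the arithmetic data $k,v,\mathbf G$ of $\Gamma_0$. A **test subgroup** of $\tilde{\mathbf G}$ is:

* for sphere types, the stabilizer of a nonzero vector in $V(k)$;
* for involution types, a $\tilde{\mathbf G}(k)$-conjugate of the preimage of the group in Lemma 3.1.

Over $F$, the image of a test subgroup is conjugate to a member of $\mathcal H$.

### 5.1 A criterion for Zariski density

Say that a test subgroup $\mathbf H$ is *good over a field* $E\supset k$ if, for every proper parabolic $E$-subgroup $\mathbf P$, there is $u\in\tilde{\mathbf G}(E)$ with $\mathbf Pu\mathbf H$ not Zariski dense.

**Lemma 5.2.**

1. *For every prime $\ell$, some test subgroup is good over $k_w$ for all $w\mid\ell$ with $w\ne v$.*
2. *Some test subgroup is good over all pseudo-finite fields containing $k$.*

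*Proof.* First suppose that $\mathbf H$ contains a maximal $E$-split torus of $\tilde{\mathbf G}$. Conjugate $\mathbf P$ so that it is defined by a cocharacter of this torus. If $\mathbf{PH}$ is dense, then $\mathfrak p+\mathfrak h=\mathfrak g$, so $\mathfrak h$ contains all the negative weight spaces. As $\mathbf H$ is reductive, $\mathfrak h$ also contains the positive ones. These spaces generate $\mathfrak g$, a contradiction. So $\mathbf H$ is good over $E$.

By Lemma 3.1, this handles the involution types. For $B_2$ and $B_4$, it suffices that $x^\perp$ have the same Witt index as $V$. For (1), use weak approximation to choose $x$ near a nonzero vector in an anisotropic kernel of each $V_w$. For (2), use Hasse–Minkowski to choose $x$ such that $x^\perp$ has square determinant. As $x^\perp$ has dimension 4 or 8, it becomes hyperbolic over every pseudo-finite field.

For $G_2$, every test subgroup works. Over the fields in question $\tilde{\mathbf G}$ is split, and $\mathbf H$ is $\mathrm{SL}_3$ or a quasi-split $\mathrm{SU}_3$. Take a regular $E$-cocharacter of $\mathbf H$. Conjugate $\mathbf P$ so that it contains this cocharacter and all its positive weight spaces. Then $\dim(\mathbf H\cap\mathbf P)\ge4$. The corresponding $\mathbf H$-orbit in the flag variety has dimension at most 4, whereas $\dim\tilde{\mathbf G}/\mathbf P\ge5$. ∎

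Let $E$ be a field of characteristic zero. Let $E_1,\dots,E_r$ be finite extensions of $E$, each with an embedding of $k$. Put
$$\mathbf R=\prod_i\operatorname{Res}_{E_i/E}\tilde{\mathbf G},\qquad\mathbf R_H=\prod_i\operatorname{Res}_{E_i/E}\mathbf H .$$

**Lemma 5.3.** *Suppose $\mathbf H$ is good over every $E_i$. Let $M\subset\mathbf R(E)$ be a subgroup such that $Mu\mathbf R_H$ is Zariski dense for every $u\in\mathbf R(E)$. Then $M$ is Zariski dense.*

*Proof.* Let $\mathbf M$ be the identity component of the closure of $M$. Every $\mathbf Mu\mathbf R_H$ is dense. If $\mathbf M$ were not reductive, the Borel–Tits theorem would place it in a proper parabolic $E$-subgroup, contradicting goodness. So $\mathbf M$ is reductive.

By Luna's theorem [Lu], generic double cosets of two reductive subgroups are closed. Hence $\mathbf R=\mathbf M\mathbf R_H$. Over $\bar E$ this gives
$$\mathfrak g\oplus\dots\oplus\mathfrak g=\operatorname{Lie}\mathbf M+(\mathfrak h_1\oplus\mathfrak h_2\oplus\cdots),$$
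where each $\mathfrak h_i\subset\mathfrak g$ is a copy of $\operatorname{Lie}\mathbf H$.

We now use Onishchik's classification ([On]; see [KKPS, Prop. 2.5]). If a simple Lie algebra is the sum of two proper reductive subalgebras, then it has type $A_n$, $B_3$ or $D_n$. For $D_n$ with $n\ge5$, one of the summands is $\mathfrak{so}_{2n-1}$.

The algebra $\mathfrak{so}_4\oplus\mathfrak{so}_{2n-4}$ has no open orbit on a sphere, since it preserves the norm of the four-dimensional component. So in all our cases, no proper reductive subalgebra $\mathfrak a$ satisfies $\mathfrak a+\mathfrak h_i=\mathfrak g$. This is where type $B_3$ must be excluded, because $\mathfrak{so}_7=\mathfrak g_2+\mathfrak{so}_6$.

It follows that $\operatorname{Lie}\mathbf M$ projects onto every factor. If it were proper, its projection to some two factors, say the first two, would be the graph of an isomorphism $\sigma$. Then $\mathfrak g=\sigma(\mathfrak h_1)+\mathfrak h_2$, which we have just excluded. ∎

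### 5.2 Passing to the congruence completion

Suppose Proposition 5.1 fails. As $\Gamma_0$ is finitely generated, there are subgroups $\Gamma_i$ with $\delta(\Gamma_i)\ge\varepsilon$ and index tending to infinity.

Fix a compact open subgroup $U=\prod_\ell U_\ell$ of $\tilde{\mathbf G}(\mathbb A_f^v)$, where $U_\ell$ collects the places $w\ne v$ above $\ell$. Put $\Lambda=\tilde{\mathbf G}(k)\cap U$, which is dense in $U$. Let $\Lambda_i$ be the preimage of $\Gamma_i$ in $\Lambda$, and let $M_i$ be its closure in $U$. Then $[\Lambda:\Lambda_i]\to\infty$. By (1), the images of the $\Lambda_i$ in $G$ have $\delta$ bounded away from zero.

We need the known cases of the congruence subgroup problem, due to Kneser, Rapinchuk, Tomanov and others ([PR, §9.5]; see also [PrR]). Consider a simply connected group of type $B_n$, $C_n$, $D_n$ ($n\ge5$), $G_2$, $F_4$, $E_7$ or $E_8$ over a number field, with rank at least 2 at a finite place $v$. Its congruence kernel for $S=\infty\cup\{v\}$ is central, and hence finite. Consequently
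$$[U:M_i]\to\infty.\tag{3}$$

Let $\nu$ be the Haar probability measure on $U$. For a test subgroup $\mathbf H$, put $U_H=U\cap\mathbf H(\mathbb A_f^v)$. We claim that there is $c_H>0$ with
$$\nu(M_i\,u\,U_H)\ge c_H\qquad\text{for all $i$ and all }u\in U.\tag{4}$$

To prove this, let $H$ be the group of $F$-points of the image of $\mathbf H$ in $\mathbf G$, and choose $g$ with $g^{-1}Hg\in\mathcal H$. The group $\Lambda_H=\Lambda\cap U_H$ has finitely many orbits on $HgK/K$. So for $\gamma\in\Lambda$, the set $\Lambda_i\gamma HgK$ is a union of $O_H(|\Lambda_i\backslash\Lambda_i\gamma\Lambda_H|)$ double cosets $\Lambda_ixK$. Each has measure $O(1/[\Lambda:\Lambda_i])$ in $\Lambda_i\backslash G$. The lower bound on $\delta$ therefore gives
$$c_H\le\frac{|\Lambda_i\backslash\Lambda_i\gamma\Lambda_H|}{[\Lambda:\Lambda_i]}\le\nu(M_i\gamma U_H).$$
The second inequality holds because $\Lambda_i\backslash\Lambda\to M_i\backslash U$ is onto with fibres of equal size. Every coset $M_iu$ meets $\Lambda$, so (4) follows.

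### 5.3 Large primes

Embed $\mathbf R=\operatorname{Res}_{k/\mathbb Q}\tilde{\mathbf G}$ in some $\mathrm{GL}_s$. For large $\ell$, we have $U_\ell=\mathbf R(\mathbb Z_\ell)$, and this group maps onto $\mathbf R(\mathbb F_\ell)=\prod_{w\mid\ell}\tilde{\mathbf G}(\mathbb F_w)$.

**Step 1.** *There is $\ell_0$ such that every $M_i$ maps onto $\mathbf R(\mathbb F_\ell)$ for every $\ell>\ell_0$.*

Otherwise, for infinitely many $\ell$, some $M_i$ has a proper image $\bar M_\ell$. Take $\mathbf H$ from Lemma 5.2(2). By (4), each set $\bar M_\ell\,u\,\mathbf R_H(\mathbb F_\ell)$ has density at least $c_H$ in $\mathbf R(\mathbb F_\ell)$.

Choose a nonprincipal ultrafilter on these primes; "most" will refer to it. Let $E$ be the ultraproduct of the $\mathbb F_\ell$, and let $M\subset\mathbf R(E)$ be the ultraproduct of the $\bar M_\ell$. The algebra $k\otimes E$ is a product of pseudo-finite fields.

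A nonzero regular function on $\mathbf R_E$ comes from nonzero functions of bounded degree on most $\mathbf R_{\mathbb F_\ell}$. These vanish on a proportion $O(1/\ell)$ of the points. So every $Mu\mathbf R_H$ is Zariski dense. By Lemma 5.3, $M$ is Zariski dense.

Let $\mathfrak a_\ell\subset\operatorname{Lie}\mathbf R(\mathbb F_\ell)$ be the span of the logarithms of the elements of order $\ell$ in $\bar M_\ell$. The ultraproduct of these spaces is $M$-invariant, so it is an ideal. Hence for most $\ell$, the space $\mathfrak a_\ell$ is a sum of simple ideals $\mathfrak g(\mathbb F_w)$.

Suppose some $\mathfrak g(\mathbb F_w)$ is missing for most $\ell$. Then the image of $\bar M_\ell$ in $\tilde{\mathbf G}(\mathbb F_w)$ has order prime to $\ell$. By Jordan's theorem it has an abelian subgroup of bounded index. So $M$ has virtually abelian image in a simple factor of $\mathbf R_E$, contradicting density. Thus $\mathfrak a_\ell$ is the whole Lie algebra for most $\ell$.

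For these $\ell$, the one-parameter unipotent groups through the elements of order $\ell$ in $\bar M_\ell$ generate $\mathbf R_{\mathbb F_\ell}$. By Nori's theorem [No, Thm. B], for $\ell$ large in terms of $s$, the group $\bar M_\ell$ contains all unipotent $\mathbb F_\ell$-points of the algebraic group generated in this way. Since $\mathbf R$ is simply connected, these points generate $\mathbf R(\mathbb F_\ell)$. This contradicts properness.

**Step 2.** *There is $\ell_1$ such that every $M_i$ contains $\prod_{\ell>\ell_1}U_\ell$.*

For large $\ell$, no proper closed subgroup of $U_\ell$ maps onto $\mathbf R(\mathbb F_\ell)$ [LS, Window 9]. Enlarge $\ell_0$ so that this holds for $\ell>\ell_0$, and so that $\ell_0\ge11$. For such $\ell$, each $M_i$ projects onto $U_\ell$. Moreover, the simple quotients and the nonabelian composition factors of $U_\ell$ are of Lie type in characteristic $\ell$.

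Choose $\ell_1\ge\ell_0$ beyond all the primes dividing the order of $\prod_{\ell\le\ell_0}U_\ell$. Suppose $\ell>\ell_1$ and $U_\ell\not\subset M_i$. By Goursat's lemma, $U_\ell$ shares a finite simple quotient with the projection of $M_i$ away from $\ell$. This simple group is a composition factor of the projection of $M_i$ to some $U_{\ell'}$ with $\ell'\ne\ell$.

That is impossible for $\ell'\le\ell_0$, because its order is divisible by $\ell$. It is impossible for $\ell'>\ell_0$, because the characteristics differ.

### 5.4 The remaining primes

By Step 2, we may replace $U$ by $\prod_{\ell\le\ell_1}U_\ell$. Pass to a subsequence along which the images of the $M_i$ in each finite quotient of $U$ stabilize. Then there is a closed subgroup $M$ such that, for each open normal subgroup $W$, we have $M_iW=MW$ for large $i$. Letting $W$ shrink in (4) gives
$$\nu(MuU_H)\ge c_H$$
for all $u\in U$ and all test subgroups $\mathbf H$.

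Fix $\ell\le\ell_1$. Let $M^{(\ell)}$ be the projection of $M$ to $U_\ell$, and now put
$$\mathbf R=\prod_{w\mid\ell,\ w\ne v}\operatorname{Res}_{k_w/\mathbb Q_\ell}\tilde{\mathbf G}.$$
Take $\mathbf H$ from Lemma 5.2(1). Sets of positive measure are Zariski dense, and $\gamma\mathbf H\gamma^{-1}$ is a test subgroup for each $\gamma\in\tilde{\mathbf G}(k)$. So $M^{(\ell)}u\gamma\mathbf R_H$ is dense for all $u\in U_\ell$ and all such $\gamma$.

Since $\mathbf R(\mathbb Q_\ell)=U_\ell\,\tilde{\mathbf G}(k)$, Lemma 5.3 shows that $M^{(\ell)}$ is Zariski dense. Its Lie algebra is therefore an ideal with nonzero projection to each simple factor. So $M^{(\ell)}$ is open.

The group $U$ has an open subgroup that is a product of pro-$\ell$ groups for distinct primes. A closed subgroup of such a product is the product of its projections. It follows that $M$ is open.

Choose such a product $W_0\subset M$ that is open and normal in $U$. Its Frattini subgroup $W$ is open and normal in $U$, and lies in the Frattini subgroup of $M$. For large $i$ we have $M_iW=M$, and hence $M_i=M$. This contradicts (3).

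This proves Proposition 5.1, Theorem 2.2 and Theorem A. ∎

## 6. Proofs of Theorems B and C

Let $G=\mathrm{SO}(V_F)$ be split, with $\dim V_F=m=2n+1\ge5$. Let $Z=\{Q_F=a\}$, with $a\ne0$. Satake parameters lie in $\mathrm{Sp}_{2n}(\mathbb C)$. The next lemma is a special case of the Jacquet module computation used by Rallis and Kudla for the theta correspondence.

**Lemma 6.1.** *Let $\mathcal X\subset Z(F)$ be closed, discrete and $\Gamma$-stable. Let $\Omega\subset Z(F)$ be compact, open and $K$-stable. Suppose the function $N(g)=\#(\mathcal X\cap g\Omega)$ is not right $G^+$-invariant. Then $L^2(\Gamma\backslash G)$ contains an infinite-dimensional unramified representation whose Satake parameter has the eigenvalue $q^{(m-4)/2}$. In particular, $\Gamma$ is not Ramanujan.*

*Proof.* The map $\phi\mapsto\sum_{x\in\mathcal X}\phi(g^{-1}x)$ from $C_c^\infty(Z(F))$ to $C^\infty(\Gamma\backslash G)$ is $G$-equivariant and sends $1_\Omega$ to $N$. By hypothesis, $N$ has nonzero projection to some infinite-dimensional irreducible unramified $\pi$. So the smooth representation $\pi$ is a quotient of $C_c^\infty(Z(F))$.

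Let $P$ be the stabilizer of the line $Ff$. Its Levi subgroup is $\mathrm{GL}_1\times\mathrm{SO}(V')$, where $V'=\{f,f'\}^\perp$. The normalized Jacquet module of $\pi$ is nonzero. Let $\chi\otimes\pi'$ be an irreducible quotient of it.

Write $x=\alpha f+\beta f'+y$, with $y\in V'$. Then $\chi\otimes\pi'$ is a quotient of the Jacquet module of the functions on one of the following two strata.

* **The stratum $\beta\ne0$.** The unipotent radical acts simply transitively on each level set of $\beta$. The Jacquet module is $C_c^\infty(F^\times)$, with trivial action of $\mathrm{SO}(V')$. So $\pi'$ is trivial, and its parameter has the eigenvalue $q^{(m-4)/2}$.
* **The stratum $\beta=0$.** The unipotent radical fixes $y\ne0$ and translates $\alpha$ transitively. Passing to the Jacquet module is integration over $\alpha$, so $z\in\mathrm{GL}_1$ acts by $|z|$. After normalization, $\chi=|\cdot|^{1-(m-2)/2}=|\cdot|^{-(m-4)/2}$.

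By Frobenius reciprocity, the eigenvalues of the parameter of $\pi$ are $\chi(\varpi)^{\pm1}$ together with those for $\pi'$. In both cases they include $q^{(m-4)/2}$. ∎

**Proof of Theorem B.** Enlarging a Ramanujan lattice preserves the property, so we may assume that $\Gamma$ is full. We have $\kappa_{37}<0.6$ and $\kappa_{m+2}/\kappa_m=4\pi/m$. So for odd $m\ge37$, Lemma 4.2 gives $0<\mathfrak m<1$. The integer-valued function $N$ of Section 4 therefore cannot be constant on a $G^+$-orbit. Apply Lemma 6.1. ∎

**Proof of Theorem C.** Identify $\mathrm{PGSp}_4$ with $\mathrm{SO}_5$. By Theorem 2.2, outside finitely many conjugacy classes there is a compact orbit $\Gamma\backslash\Gamma gH$, with $H$ the stabilizer of some $x_a$, such that $\mu(\Gamma\backslash\Gamma gHK)<1/b$.

Take $\mathcal X=\Gamma gx_a$ and $\Omega=Kx_a$. The set $\mathcal X$ is closed and discrete because the orbit is compact. The support of $N$ is $\Gamma\backslash\Gamma gHK$, which is too small to be $G^+$-invariant. Lemma 6.1 gives an infinite-dimensional unramified $\pi\subset L^2(\Gamma\backslash G)$ with Satake eigenvalue $q^{1/2}$.

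The last eigenvalue column of [FLW, Table 3] lists the Satake eigenvalues multiplied by $q^{3/2}$. So for $\pi$ it contains $q^2$. The infinite-dimensional unitary unramified types are I, IIb, IIIb, Vd and VId. For each of them, every entry of modulus $q^2$ in that column also appears in the column for $L_{P_1}$. Hence $q^2$ is a nontrivial eigenvalue of $L_{P_1}$.

Finally, the unitarity conditions in [FLW, Table 1] show that all entries in the $L_{P_1}$ column have modulus at most $q^2$, except those of the one-dimensional representations. ∎
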